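\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{fk}{The Feige--Kilian Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\EXP}{\mathrm{EXP}}

\begin{document}

\title{Interpolation of data by smooth convex or monotone functions requires exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Fefferman, Israel and Luli \cite{FIL} proved a finiteness principle for nonnegative $C^m$ interpolation, and proposed it as a first step toward efficient algorithms for interpolation under constraints. The other two classical shape constraints are convexity and monotonicity. We prove that these admit no efficient algorithm in general. In a fixed dimension, it takes exponential time to estimate the least $C^m$ norm of an interpolant, even if an arbitrarily large constant factor may be lost. The lower bound rests on no unproved hypothesis from complexity theory.

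We begin with some notation. Let $Q=[-1,1]^n$. The norm $\|F\|_{C^m(\Omega)}$ is the supremum over $\Omega$ of $|\partial^\gamma F|$ for $|\gamma|\le m$. The seminorm $|F|_{m,\Omega}$ is the essential supremum over $\Omega$ for $|\gamma|=m$ only. The letters $c$, $C$, $C^\#$ stand for positive constants determined by $m$ and $n$.

The \emph{shape} under discussion is either ``convex'' or ``monotone'', where monotone means nondecreasing in each variable. For monotone $F\in C^m_{loc}(\R^n)$ we put $\|F\|=\|F\|_{C^m(\R^n)}$. A bounded convex function on $\R^n$ is constant, so for convex $F\in C^m_{loc}(\R^n)$ we put instead
\[
\|F\|=\max\{\|F\|_{C^m(Q)},\ |F|_{2,\R^n},\dots,|F|_{m,\R^n}\}.
\]

By \emph{data} we mean a set $E\subset Q$ of $N$ points and a function $f:E\to\R$.
\begin{itemize}
\item The data are \emph{good} if some $F\in C^m_{loc}(\R^n)$ of the given shape satisfies $F=f$ on $E$ and $\|F\|\le1$.
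\item An \emph{$(M,\delta)$-fit} is a function $F\in C^{m-1,1}(Q)$ of the given shape such that $|F-f|\le\delta$ on $E$ and $|F|_{m,Q}\le M$.
\end{itemize}
The input of the \emph{gap problem} consists of rational data and rational numbers $M\ge C^\#$, $\delta>0$, all written in binary. We must answer ``yes'' if the data are good, and ``no'' if they have no $(M,\delta)$-fit. In all other cases either answer is allowed.

One may define the least norm of an interpolant using $Q$ or $\R^n$, the norm or the seminorm, $C^m$ or $C^{m-1,1}$. In every version, an algorithm that computes it up to a constant factor solves the gap problem for large $M$.

Recall that $\EXP$ is the class of languages that a deterministic Turing machine decides in time $2^{\mathrm{poly}}$. Here is our main result.

\begin{theorem}\label{main}
Fix a shape and integers $m$, $n$ as in one of the following cases.
\begin{description}
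\item[(A) CONVEX CASE] $m\ge3$ and $n\ge6$.
\item[(B) MONOTONE CASE] $m\ge4$ and $n\ge13$.
\end{description}
Then the gap problem is $\EXP$-complete. It remains $\EXP$-hard for each fixed $M\ge C^\#$, and also for $M=C^\#2^N$. Consequently, every deterministic algorithm for it takes more than $2^{L^c}$ steps on infinitely many inputs, where $L$ is the length of the input.
\end{theorem}

The condition $m\ge3$ in (A) is sharp: for $m=2$ the problem can be solved in polynomial time (Section \ref{consequences}). Thus the transition occurs between convex functions with Lipschitz gradient and convex functions with Lipschitz Hessian.

One might hope to compute a nearly optimal interpolant without ever estimating its norm. That is just as hard.

\begin{theorem}\label{evaluation}
Assume (A) or (B), and let $\mathcal L\in\EXP$. From a word $w$ and a rational $M\ge1$ one can compute in polynomial time good data, a number $\delta>0$, points $x_1,\dots,x_4\in Q$ and numbers $c_0,\dots,c_4$, all rational, with the following property. For every $(M,\delta)$-fit $F$, the quantity $c_0+\sum_{i=1}^4c_iF(x_i)$ is at least $2/3$ if $w\in\mathcal L$, and at most $-2/3$ if $w\notin\mathcal L$.
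\end{theorem}

Interpolation algorithms are often analyzed by counting operations on exact real numbers as a function of $N$. In that setting the obstruction appears for a fixed $N$.

\begin{theorem}\label{real}
Assume (A) or (B). For a certain $N=N(m,n)$, regard data on $N$ points as elements of $\R^{N(n+1)}$. Let $S\subset\R^{N(n+1)}$ be semialgebraic, or more generally definable in an o-minimal expansion of the real field. If $S$ contains all good data, then for every $M$ it also contains data that have no $(M,0)$-fit.

In particular, no algorithm using a bounded number of arithmetic operations, comparisons, exponentials and logarithms computes the least norm for $N$ points up to a constant factor.
\end{theorem}

These results should be compared with the known algorithms. Without constraints, Fefferman and Klartag \cite{FK1,FK2} compute a nearly optimal interpolant and the order of magnitude of its norm in $O(N\log N)$ operations, for all $m$ and $n$. For nonnegative functions, Theorem 3 and Section 3 of \cite{FIL} reduce the estimation of the least norm to a fixed semialgebraic test on subsets of $E$ of bounded size. This takes polynomial time for all $m$ and $n$. Faster algorithms for nonnegative and range-restricted $C^2$ interpolation appear in \cite{JL,FJL}, and for approximate smooth selection in \cite{FG}.

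For convex functions, the $C^{1,1}$ extension problem for jets was solved by Azagra and Mudarra \cite{AM1}, and for finite sets by Taylor, Hendrickx and Glineur \cite{THG}; see also \cite{ALM}. Higher smoothness on convex sets is treated in \cite{AM2}. Drake \cite{D} proved finiteness principles for strongly convex $C^{1,1}$ functions, and expressed the hope that they would lead to a convex analogue of the Fefferman--Klartag algorithm. Jiang and Luli \cite{JL2} recently found optimal monotone $C^{1,1}$ interpolants on the line. We know of no earlier hardness result for either constraint when the dimension is fixed and a large factor in the norm may be lost.

All of this work descends from Whitney \cite{W} and from the finiteness principles of Brudnyi and Shvartsman \cite{BS}, Fefferman \cite{F}, and Fefferman, Israel and Luli \cite{FIL0}. From complexity theory we borrow the theorem of Feige and Kilian \cite{FeK} on refereed games, and the description of strategies by linear programs due to Koller, Megiddo and von Stengel \cite{KMS}. Hardness of succinctly described linear programs is an old theme; see \cite{MHR}. The new ingredient here is a geometric simulation of such programs (Theorem \ref{simulation}).

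The idea in the convex case is as follows. We place the data on several parallel $3$-planes that are very close together. The values of a transversal derivative of $F$ along these planes serve as exponentially many unknowns. By convexity, a few data points can force this derivative to be nearly constant along a whole segment, or along a whole family of parallel segments. Smoothness forces linear relations between its values on different planes. Together, these effects let $N$ points impose a linear program of exponential size.

Our data have exponentially small separations, and the proof of Theorem \ref{main} shows that $\delta$ must be very small in any hard instance. We do not claim that the dimensions $6$ and $13$ are optimal, and we leave open the monotone case with $m=3$.

\section{Notation and Preliminaries}

\subsection{Background Notation}

Given an input of length $L\ge2$, we call a positive number \emph{moderate} if it is at most $2^{L^k}$. Here $k$ depends only on $m$, $n$, and the language $\mathcal L$ if there is one. The letter $A$ denotes moderate numbers and may change from line to line.

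Each construction below chooses a bounded number of parameters in a stated order. Each parameter must be large or small enough in terms of a moderate bound determined by the input and the earlier parameters. It can therefore be taken of the form $2^{\pm L^k}$ with $k$ fixed, and written down in polynomial time. A bound $A$ never depends on a parameter that has not yet been chosen.

Fix an odd $C^m$ function $\psi$ on $\R$, piecewise polynomial with rational coefficients and breakpoints, such that $\psi(t)=t$ on $[-1,1]$, $\psi$ is concave on $[0,\infty)$, and $\psi$ is constant on $[2,\infty)$. Thus $0\le\psi'\le1$ and $|\psi|\le2$.

We will use two elementary properties of convex functions.

\begin{lemma}\label{convexity}
\begin{description}
\item[(a)] Let $G$ be convex on a centrally symmetric polytope. If $|G-\gamma|\le\eps$ at the vertices and the center, for a constant $\gamma$, then $|G-\gamma|\le3\eps$ everywhere.
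\item[(b)] Let $G$ be convex on $[-R,R]^3$, with $|G|\le K$ on $[-2T,2T]^3$ and $R\ge4T$. Suppose $G(\pm Re)\le\kappa R$ for a coordinate vector $e$. Then
\[
|G(x+re)-G(x)|\le|r|(\kappa+3K/R)\quad\text{whenever }x,\,x+re\in[-T,T]^3.
\]
\end{description}
\end{lemma}

\begin{proof}
In (a), the vertices give $G\le\gamma+\eps$. If $x_0$ is the center, then $G(x)\ge2G(x_0)-G(2x_0-x)\ge\gamma-3\eps$.

In (b), let $r>0$ and $\theta=r/R$. Since $x+re=(1-2\theta)x+\theta(2x)+\theta(Re)$, we have $G(x+re)\le G(x)+3K\theta+\kappa r$. The same argument applies to $-e$.
\end{proof}

\subsection{Shift Systems and Link Systems}

A \emph{shift system} has an unknown $u:\{1,\dots,T\}\to\R$ and a list of conditions of the form
\begin{equation}\label{shift}
\sum_{\nu=1}^rc_\nu\,u(a_\nu+k)\ge c_0\qquad\text{for }k=0,\dots,K.
\end{equation}
Here $r\ge1$, the $c_\nu$ are rational, $c_1,\dots,c_r\neq0$, and all arguments lie in $\{1,\dots,T\}$. The integers $T$, $K$, $a_\nu$ are written in binary, so there may be exponentially many unknown values. We call $u$ an \emph{$\eps$-solution} if $|u|\le1+\eps$ and each inequality holds up to an error $\eps$. A \emph{solution} is a $0$-solution.

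A \emph{link system} has three unknowns $u_0,u_1,u_2:\{1,\dots,T\}\to\R$, where $T\ge2$. For $s=(s_1,s_2)$ we write
\[
U(s)=\bigl(u_0(s_2),\,u_1(s_1),\,u_2(s_1)\bigr).
\]
The system is a list of \emph{links} $(\alpha_j,\beta_j,I_j)$, $1\le j\le J$, where $\alpha_j\in\mathbb Q^3$, $\beta_j\in\mathbb Q$, and
\[
I_j=\{(r,r+d_j):a_j\le r\le b_j\}\subset[1,T]^2
\]
is a segment with integer endpoints, possibly a single point. We require the $\alpha_j$ to be distinct, to have coordinate sum $1$, and to differ from the three coordinate vectors. In measuring the length of the system, we give each $a_j,b_j,d_j$ a sign and as many digits as $T$.

The $j$-th link demands that $\alpha_j\cdot U(s)=\beta_j$ at the integer points $s\in I_j$. A \emph{solution} meets all these demands and has $|u_0|,|u_1|,|u_2|\le1$. An \emph{$\eps$-solution} meets them up to an error $\eps$ and has $|u_0|\le1+\eps$.

\begin{lemma}\label{links}
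From a shift system one can compute in polynomial time a link system, with a larger $T$, such that the following hold. Each solution $u$ of the shift system is the restriction of $u_0$ for some solution of the link system. For each $\eps$-solution of the link system, $u_0$ restricts to an $A\eps$-solution of the shift system.
\end{lemma}

\begin{proof}
Normalize each condition \eqref{shift} so that $\sum_{\nu=0}^r|c_\nu|\le1$. Append to $u$ new blocks $P_1,\dots,P_r,S$, each of $K+1$ entries, and replace the condition by the equations
\[
P_\nu(k)=P_{\nu-1}(k)+c_\nu u(a_\nu+k),\qquad P_r(k)-c_0=\tfrac12(1+S(k)),
\]
where $P_0=0$. Call the enlarged unknown $u_0$. A solution extends with all new entries in $[-1,1]$. Conversely, these equations and $S\ge-1$ imply \eqref{shift}.

After splitting a term into two halves if necessary, each equation reads $\sum_{i=0}^2\gamma_iu_0(k_i+k)=\gamma$ with $\gamma_0\gamma_1\gamma_2\ne0$. Reserve for it a new block $\{k',\dots,k'+K\}$ of arguments of $u_1$ and $u_2$. Replace it by the three links
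\begin{gather*}
\theta u_0(k_1+k)-u_1(k'+k)=0,\qquad\theta u_0(k_2+k)-u_2(k'+k)=0,\\
\theta\gamma_0u_0(k_0+k)+\gamma_1u_1(k'+k)+\gamma_2u_2(k'+k)=\theta\gamma.
\end{gather*}
The three coefficient vectors span distinct lines. None of these lines is a coordinate axis, and each of them determines $\theta$. We take the first $\theta\in\{\frac12,\frac13,\dots\}$ for which the three coordinate sums are nonzero and none of the lines has been used before. Only $O(J)$ values are excluded. Then we divide each link by its coordinate sum.

In passing back from the links to \eqref{shift}, errors grow by a moderate factor that depends only on the coefficients.
\end{proof}

We always extend a solution of a link system to real arguments, as follows. Fix a smooth $\phi\ge0$, supported in $[-\frac34,\frac34]$, with $\sum_{k\in\mathbb Z}\phi(r-k)=1$. Set $u_i(r)=\sum_{k=1}^Tu_i(k)\phi(r-k)$. Then
\begin{gather}
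|u_i|\le1,\quad\|u_i\|_{C^m(\R)}\le C,\quad u_i=0\text{ outside }(0,T+1);\label{ext1}\\
\alpha_j\cdot U(r,r+d_j)=\beta_j\quad\text{for all real }r\in[a_j-\tfrac14,b_j+\tfrac14].\label{ext2}
\end{gather}

\subsection{Refereed Games}

We need systems that remain hard when errors of size $2^{-\mathrm{poly}}$ are tolerated. A direct simulation of an exponentially long computation may amplify errors too much. We use the following theorem instead.

\begin{fk}
Let $\mathcal L\in\EXP$. There is a game of the following kind between two players, Alice and Bob. On input $w$, a referee privately tosses $p$ coins, where $p$ is a polynomial in the length of $w$. In each of $p$ rounds he sends a one-bit question to each player and receives a one-bit answer from each. He then declares one player the winner. The questions and the verdict are computed in polynomial time from $w$, the coins, and the earlier answers. The players may randomize, and neither sees the other's messages.

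If $w\in\mathcal L$, Alice has a strategy that wins with probability at least $9/10$ against every strategy of Bob. If $w\notin\mathcal L$, Bob has such a strategy against Alice.
\end{fk}

This is the inclusion $\EXP\subset\mathrm{RG}$ of \cite{FeK}; see also \cite[Section 1.3]{GW}. We have reduced the error by sequential repetition, and have cut the messages into single bits, padding with dummy bits.

\begin{lemma}\label{hard}
Let $\mathcal L\in\EXP$. From $w$ one can compute in polynomial time a shift system and a rational $\eps\in(0,\frac12)$ such that the following hold. The system has a solution. Every $\eps$-solution satisfies $u(1)\ge2/3$ if $w\in\mathcal L$, and $u(1)\le-2/3$ if $w\notin\mathcal L$.
\end{lemma}

\begin{proof}
A \emph{record} $k=(q,a,q',a',r)\in\{0,1\}^{5p}$ lists Alice's questions and answers, Bob's questions and answers, and the coins. Let $W(k)=1$ if the listed questions are the ones the referee would ask and Alice wins; otherwise let $W(k)=0$.

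As in \cite{KMS}, Alice's strategies correspond to \emph{plans} $(x_0,\dots,x_p)$. In a plan, $x_0=1$, each $x_i\ge0$ is a function of $(q_1,a_1,\dots,q_i,a_i)$, and $\sum_{a_i}x_i=x_{i-1}$. The number $x_i$ is the probability that she answers $a_1,\dots,a_i$ when asked $q_1,\dots,q_i$. Minimizing over Bob's deterministic strategies, we see that a plan guarantees her the winning probability
\[
v=\sum_{q_1'}\min_{a_1'}\cdots\sum_{q_p'}\min_{a_p'}\ \sum_{q,a}2^{-p}\sum_r\min(x_p,W).
\]
Thus $2^{-3p}v$ is obtained from $\min(x_p,W)$ by eliminating the $5p$ digits one at a time, each by an average or a minimum.

We now express this by a shift system. Identify records with the integers $0\le k<2^{5p}$. An \emph{array} is a block of $2^{5p}$ consecutive entries of $u$, indexed by records and required to be nonnegative. We use polynomially many disjoint arrays, none containing $u(1)$. Any linear equation or inequality between shifted arrays, on an interval of values of $k$, is an admissible condition. The following three devices have exact solutions with values in $[0,1]$. In an $\eps$-solution they work up to an error $A\eps$.

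\emph{Digits.} The conditions $D_i(k)=0$ for $k<2^i$ and $D_i(k+2^i)=1-D_i(k)$ make $D_i(k)$ the $i$-th binary digit of $k$.

\emph{Gates.} The condition $X=1-X'$ simulates negation. The conditions $X\le X'$, $X\le X''$, $X\ge X'+X''-1$ simulate conjunction. At each gate the largest error at most doubles and increases by $\eps$. Using a circuit of polynomial size, we obtain an array equal to $W$.

\emph{Flips.} Given an array $X$, introduce an array $X^{[i]}$ subject to
\[
|X^{[i]}(k)-X(k+2^i)|\le D_i(k),\qquad|X^{[i]}(k)-X(k-2^i)|\le1-D_i(k),
\]
wherever the arguments are in range. Then $X^{[i]}$ is $X$ with the $i$-th digit of its argument reversed.

Using flips, we introduce arrays $X_0,\dots,X_p$ and impose the conditions that define a plan, including independence of the irrelevant digits. Next we introduce arrays $V_0,\dots,V_{5p}$, with $V_0\le\min(X_p,W)$ and
\[
V_l\le\tfrac12\bigl(V_{l-1}+V_{l-1}^{[i]}\bigr)\qquad\text{or}\qquad V_l\le\min\bigl(V_{l-1},V_{l-1}^{[i]}\bigr),
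\]
according as the $l$-th step eliminates the digit $i$ by an average or a minimum. Put $V=2^{3p}V_{5p}(0)$. Every plan gives an exact solution of these conditions with $V=v$.

Conversely, take an $\eps$-solution. We round $(X_i)$ to a plan by induction on $i$. Let $x_i(\dots,q_i,0)$ be the point of $[0,x_{i-1}]$ nearest to the value of $X_i$ at the record with these entries and zeros elsewhere. Let $x_i(\dots,q_i,1)=x_{i-1}-x_i(\dots,q_i,0)$. Then
\[
\sup|X_i-x_i|\le2\sup|X_{i-1}-x_{i-1}|+A\eps.
\]
Hence $|X_p-x_p|\le A\eps$, and so $V\le v+A\eps$ for this plan.

Repeat the construction for Bob to obtain $V'$. Finally, impose
\[
V\ge\tfrac9{20}(1+u(1)),\qquad V'\ge\tfrac9{20}(1-u(1)).
\]
If $w\in\mathcal L$, there is a solution with $u(1)=1$. Also, no plan guarantees Bob more than $1/10$. Every $\eps$-solution therefore has $V'\le\frac1{10}+A\eps$ and $u(1)\ge\frac79-A\eps$. The case $w\notin\mathcal L$ is symmetric. We choose $\eps$ with $A\eps\le\frac19$.
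\end{proof}

\subsection{The Simulation Theorem}

The next two sections prove the following result.

\begin{theorem}\label{simulation}
Assume (A) or (B). From a link system $\Sigma$ and rational numbers $0<\eps<1$, $M\ge1$, one can compute in polynomial time rational data $(E,f)$, a rational $\delta>0$, and an expression $\mathcal O(F)=c_0+\sum_{i=1}^4c_iF(x_i)$, such that the following hold.
\begin{description}
\item[(i)] If $\Sigma$ has a solution, then the data are good.
\item[(ii)] If $F$ is an $(M,\delta)$-fit, then $\Sigma$ has an $\eps$-solution with $u_0(1)=\mathcal O(F)$.
\item[(iii)] We have $N\le CJ$, and $N$ depends only on the shape, $m$, $J$, and the number of $I_j$ that are single points. If the $d_j$ vary while the rest of the input stays fixed, then the points of $E$ and the values of $f$ are polynomials of degree at most $3$ in the $d_j$.
\end{description}
\end{theorem}

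It suffices to treat $n=6$ in case (A) and $n=13$ in case (B). For larger $n$ we place the data in a coordinate subspace, extend interpolants to be constant in the other variables, and restrict fits to the subspace.

In (i), it suffices to produce an interpolant with $\|F\|\le C$. Indeed, we can run the construction with $CM$ in place of $M$ and then divide $f$ and $\delta$ by $C$.

In both sections the first parameter is a number $\eps_1\le1$. In (ii) we will obtain an $A\eps_1$-solution, where $A$ depends only on $\Sigma$. We choose $\eps_1\le\eps/A$ for this $A$. The notation $O(\cdot)$ refers to constants that depend only on $m$.

\section{$C^m$ Interpolation by Convex Functions}

Let $m\ge3$ and $n=6$. We use stretched coordinates $x=(s_1,s_2,t)\in\R^3$, $Y\in\R^2$, $Z\in\R$. They represent the point
\[
\pi(x,Y,Z)=(x/R,\ \rho Y,\ \sigma Z)\in\R^6,
\]
where $R$ will be large and $\rho,\sigma$ small. The data will have $Z=\pm1$, and $Y$ will lie in a finite set of \emph{labels}.

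\subsection{Labels and Data}

Let $\ell(Y)=(1-Y_1-Y_2,\,Y_1,\,Y_2)$. There are three kinds of labels.
\begin{description}
\item[Axis labels:] $o_0=(0,0)$, $o_1=(1,0)$, $o_2=(0,1)$.
\item[Link labels:] the points $\mu_j$ with $\ell(\mu_j)=\alpha_j$.
\item[Null labels:] the points $(D+i,k)$ for integers $1\le i\le m-3$ and $0\le k\le m-2$. Here $D$ is a moderate integer with $D\ge2|\mu|$ for every axis or link label $\mu$.
\end{description}
The labels are distinct. Put
\[
\omega(Y)=\prod_{i=1}^{m-3}\Bigl(1-\frac{Y_1}{D+i}\Bigr),\qquad p(Y)=\omega(Y)\ell(Y).
\]
Then $p$ has degree $m-2$, $\omega(o_0)=1$, and $c\le\omega\le C$ at the axis and link labels. When $m=3$ there are no null labels and $\omega=1$.

For every polynomial $P$ of degree at most $m-2$ and every $j$, we have
\begin{equation}\label{relation}
\Bigl|\frac{P(\mu_j)}{\omega(\mu_j)}-\sum_{i=0}^2\alpha_{j,i}\frac{P(o_i)}{\omega(o_i)}\Bigr|\le A\sum_{\mu\text{ null}}|P(\mu)|.
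\end{equation}
Indeed, if $P$ vanishes at the null labels, then it vanishes on the lines $Y_1=D+i$. Hence $P/\omega$ is affine and the left side is zero. The linear functional on the left is therefore a combination of evaluations at null labels. By Cramer's rule, its coefficients can be taken to have moderate size.

Choose, in this order,
\[
\eta\le\eps_1/T^2,\qquad\Lambda\ge C/\eta,\qquad R\ge10\Lambda T^3/\eps_1.
\]
Set
\[
W(Y,Z)=(1+|Y|^2)^{m-2}+Z^2.
\]
Choose $\eta'>0$ so that $9\eta'R^2W(\mu,1)\le\eps_1$ for all labels $\mu$, and then choose $\Lambda'\ge A/\eta'$.

Let $g(t)=|t-\psi(t)|$. Then $g=0$ on $[-1,1]$, $g(t)\le|t|$, and $g''=|\psi''|$. Let $h_1(r)=\int_0^r2T\psi(r'/2T)\,dr'$. This function is convex, equals $r^2/2$ for $|r|\le2T$, and satisfies $0\le h_1(r)\le4T|r|$. Put
\[
h(x)=h_1(s_1)+h_1(s_2)+h_1(t),\qquad H(x)=\tfrac12g(t)+\eta h(x).
\]
To each label we attach a function of $x$:
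\begin{align*}
\Gamma_{o_0}&=\tfrac12g(t)+\Lambda s_2^2,\qquad\Gamma_{o_1}=\Gamma_{o_2}=\Lambda(s_1^2+t^2),\qquad\Gamma_\mu=0\ \text{ for null }\mu,\\
\Gamma_{\mu_j}&=\Lambda'\bigl[t^2+(s_2-s_1-d_j)^2(10^3R^2+s_1^2)+(s_1-b_j)_+^{m+1}+(a_j-s_1)_+^{m+1}\bigr].
\end{align*}
We also attach a finite set $X_\mu\subset\R^3$ and a function $\varphi_\mu^*$ on it.
\begin{itemize}
\item For an axis label, $X_\mu$ consists of $0$, $\pm6Te_i$ and $\pm Re_i$ $(i=1,2,3)$, and $\varphi_\mu^*=0$.
\item For $\mu=\mu_j$, it consists of the points $(s,t)$ with $s$ an endpoint or the midpoint of $I_j$ and $t\in\{0,1\}$. Here $\varphi_\mu^*=t\,\omega(\mu_j)\beta_j$.
\item For a null label, it consists of the points $(s,t)$ with $s$ a vertex or the center of $[0,T]^2$ and $t\in\{0,1\}$. Here $\varphi_\mu^*=0$.
\end{itemize}

The last parameter is a small $\tau>0$. We set
\[
\rho=\tau^4,\qquad\sigma=\tau^{4m-6},\qquad\lambda=\tau^{8m-11}.
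\]
Since $m\ge3$, these numbers satisfy
\begin{gather}
\frac\lambda{\rho^m},\quad\frac\lambda{\rho^{2m-4}},\quad\frac\lambda{\sigma\rho^{m-2}},\quad\frac\lambda{\sigma^2}\ \le\ \tau,\label{scale1}\\
\frac{\sigma\rho^{m-1}}\lambda=\tau.\label{scale2}
\end{gather}
By \eqref{scale1}, we will be free to prescribe the even part of $F$ in $Z$ separately at each label. By \eqref{scale2}, the odd part will have to behave like a polynomial in $Y$.

The set $E$ consists of the points $\pi(x,\mu,\pm1)$, for all labels $\mu$ and all $x\in X_\mu$. At such a point we define
\begin{equation}\label{data}
f=\lambda\bigl[\Gamma_\mu(x)\pm\varphi_\mu^*(x)+H(x)+3\eta'W(\mu,1)|x|^2\bigr]+\rho^2|\mu|^2+\sigma^2.
\end{equation}
Let $\delta=\lambda\eps_1$. For small $\tau$ we have $E\subset Q$. The data are rational and computable in polynomial time. They satisfy (iii), because $\Gamma_{\mu_j}=\Lambda't^2$ and $H=\eta|x|^2/2$ on $X_{\mu_j}$.

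\subsection{From a Solution to an Interpolant}

Let $U$ come from a solution of $\Sigma$, and put $\varphi_Y(x)=\psi(t)\,p(Y)\cdot U(s)$. By \eqref{ext1} and \eqref{ext2},
\begin{equation}\label{match}
\varphi_\mu=\varphi_\mu^*\text{ on }X_\mu,\text{ for every label }\mu.
\end{equation}
For the axis labels, note that each point of $X_\mu$ has $t=0$ or $s=0$.

\begin{lemma}\label{gadget}
For every label $\mu$ and every $Z\in\R$, the function
\[
\Gamma_\mu+Z\varphi_\mu+Z^2\bigl(H+\eta'|x|^2\bigr)
\]
is convex on $\{|x|\le10R\}$.
\end{lemma}

\begin{proof}
Fix a direction $\xi=(\xi_1,\xi_2,\xi_3)$. For null labels there is nothing to prove, since $\varphi_\mu=0$.

\underline{Let $\mu=o_0$.} Then $\varphi_\mu=\psi(t)u_0(s_2)$, so
\[
\partial_\xi^2\varphi_\mu=\psi''u_0\,\xi_3^2+\mathcal E,\qquad\mathcal E=2\psi'u_0'\,\xi_2\xi_3+\psi u_0''\,\xi_2^2.
\]
Because $|u_0|\le1$, we have $|Z\psi''u_0|\le\frac12(1+Z^2)g''$. Also, $h_1''=1$ on the supports of $u_0$ and $\psi'$. Therefore $|\mathcal E|\le C|\xi_2|(\partial_\xi^2h)^{1/2}$, and
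\[
|Z\mathcal E|\le2\Lambda\xi_2^2+Z^2\eta\,\partial_\xi^2h
\]
since $\Lambda\eta\ge C$. These two estimates give the assertion.

\underline{Let $\mu=o_1$ or $o_2$.} For the same reason, $|\partial_\xi^2\varphi_\mu|\le C(|\xi_1|+|\xi_3|)(\partial_\xi^2h)^{1/2}$. Hence $|Z\partial_\xi^2\varphi_\mu|\le\partial_\xi^2\Gamma_\mu+Z^2\eta\,\partial_\xi^2h$.

\underline{Let $\mu=\mu_j$.} Use the coordinates $(s_1,\nu,t)$, where $\nu=s_2-s_1-d_j$, and write $\xi_\nu=\xi_2-\xi_1$. Let $\iota=0$ if $s_1\in[a_j-\frac14,b_j+\frac14]$, and $\iota=1$ otherwise. Define $\Delta\ge0$ by
\[
\Delta^2=\xi_3^2+\xi_\nu^2+(\nu^2+\iota)\xi_1^2.
\]
By \eqref{ext2}, the second derivative of $\varphi_\mu$ in $s_1$, at fixed $\nu$ and $t$, vanishes where $\nu=\iota=0$. By \eqref{ext1}, it is therefore at most $A(|\nu|+\iota)$ in absolute value. Thus $|\partial_\xi^2\varphi_\mu|\le A\Delta|\xi|$. On the other hand, for $K=10^3R^2$ and $|s_1|\le10R$,
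\begin{align*}
\partial_\xi^2\bigl[\nu^2(K+s_1^2)\bigr]&=2(K+s_1^2)\xi_\nu^2+8\nu s_1\xi_\nu\xi_1+2\nu^2\xi_1^2\\
&\ge(2K-14s_1^2)\xi_\nu^2+\nu^2\xi_1^2\ \ge\ \xi_\nu^2+\nu^2\xi_1^2.
\end{align*}
Hence $\partial_\xi^2\Gamma_\mu\ge c\Lambda'\Delta^2$. Since $\Lambda'\eta'\ge A$, we conclude that $|Z\partial_\xi^2\varphi_\mu|\le\partial_\xi^2\Gamma_\mu+2\eta'Z^2|\xi|^2$.
\end{proof}

We now patch the labels together. For each label $\mu\ne o_0$, take a smooth bump $0\le\chi_\mu\le1$ on $\R^2$ with $\chi_\mu(\mu)=1$. We choose the supports to be disjoint discs of radius at most $1$ that miss $o_0$. Since the labels are distinct rational points, the bumps can have moderate $C^m$ norms. Let $\chi_{o_0}=1-\sum_{\mu\ne o_0}\chi_\mu$, and define
\begin{align*}
\Phi(x,Y,Z)={}&\sum_\mu\chi_\mu(Y)\bigl[\Gamma_\mu(x)+\Lambda'|p(Y)-p(\mu)|^2|x|^2\bigr]\\
&+Z\varphi_Y(x)+Z^2H(x)+3\eta'W(Y,Z)|x|^2.
\end{align*}
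The Hessian of $\varphi_Y-\varphi_\mu$ has norm at most $C|p(Y)-p(\mu)|$. Hence
\[
\Lambda'|p(Y)-p(\mu)|^2|x|^2+Z(\varphi_Y-\varphi_\mu)+\eta'Z^2|x|^2
\]
is convex in $x$. Add this to the function in Lemma \ref{gadget}, multiply by $\chi_\mu(Y)$, and sum over $\mu$. As $Z^2\le W$, we obtain
\begin{equation}\label{partial}
\partial_\xi^2\Phi\ge\eta'W|\xi|^2\quad\text{for }|x|\le10R\text{ and all }Y,\ Z,\ \xi\in\R^3.
\end{equation}

Write the points of $\R^6$ as $(x',y,z)$, and let $B_r$ be the ball of radius $r$ about $0$. On $B_{10}$, define
\[
F_0=\lambda\,\Phi\circ\pi^{-1}+|y|^2+z^2.
\]
By \eqref{data} and \eqref{match}, $F_0=f$ on $E$.

The function $\Phi$ is a sum of polynomially many products. In each, one factor is a function of $x$ with moderate $C^m$ norm on $\{|x|\le10R\}$. The other factor is one of the following: a compactly supported function of $Y$ with moderate $C^m$ norm; a monomial $Y^\gamma$ with $|\gamma|\le2m-4$; a monomial $ZY^\gamma$ with $|\gamma|\le m-2$; or $Z^2$. The four bounds in \eqref{scale1} therefore give
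\begin{equation}\label{small}
\|\lambda\,\Phi\circ\pi^{-1}\|_{C^m(B_{10})}\le A\tau.
\end{equation}

We check that $F_0$ is convex for small $\tau$. Split its Hessian into blocks according to $x'$ and $(y,z)$. By \eqref{partial} and \eqref{small}, the diagonal blocks are at least $\lambda\eta'W$ and $1$ times the identity. The list of factors above shows that
\[
|\nabla_x\partial_Z\Phi|\le AW^{1/2},\qquad|\nabla_x\nabla_Y\Phi|\le A(1+|Y|)^{m-3}W^{1/2}.
\]
On $B_{10}$ we have $\rho^{-1}(1+|Y|)^{m-3}\le C\rho^{2-m}\le C\sigma^{-1}$. So the squared norm of the off-diagonal block is at most $A\lambda^2\sigma^{-2}W=A\tau\lambda W$. Once $A\tau\le\eta'$, the Hessian is positive semidefinite.

It remains to extend $F_0$. Let $\chi$ be a smooth cutoff equal to $1$ on $B_5$ and supported in $B_9$. Let $\Psi$ be a smooth radial convex function that vanishes on $B_3$ and whose second radial derivative is $1$ outside $B_4$. Then $\Psi$ is uniformly convex on $B_9\setminus B_5$, and its derivatives of orders $2,\dots,m$ are bounded. Since $\|F_0\|_{C^m(B_{10})}\le C$, the function $F=\chi F_0+C'\Psi$ is convex on $\R^6$ for a large constant $C'$, and $\|F\|\le C$. It agrees with $F_0$ on $Q\subset B_3$. This proves (i).

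\subsection{From a Fit to an Approximate Solution}

Let $F$ be any $(M,\delta)$-fit. For each label $\mu$, the functions
\[
G_\mu^\pm(x)=\lambda^{-1}\bigl[F(\pi(x,\mu,\pm1))-\rho^2|\mu|^2-\sigma^2\bigr]
\]
are convex on $[-R,R]^3$. By \eqref{data} and the choice of $\eta'$,
\begin{equation}\label{known}
G_\mu^\pm=\Gamma_\mu\pm\varphi_\mu^*+H+O(\eps_1)\quad\text{on }X_\mu.
\end{equation}
For $s\in[0,T]^2$ define
\[
B(s,Y)=\frac1{2\lambda}\sum_\pm\pm\bigl[F(\pi(s,1,Y,\pm1))-F(\pi(s,0,Y,\pm1))\bigr].
\]
Thus $B(s,\mu)=\frac12\sum_\pm\pm[G_\mu^\pm(s,1)-G_\mu^\pm(s,0)]$ for each label $\mu$.

For a link or null label, $H=O(\eps_1)$ on $X_\mu$, while $\Gamma_\mu\pm\varphi_\mu^*$ depends only on $t$ there. Lemma \ref{convexity}(a), applied for $t=0$ and $t=1$, gives
\begin{equation}\label{flat}
\begin{aligned}
B(s,\mu_j)&=\omega(\mu_j)\beta_j+O(\eps_1)&&\text{for }s\in I_j,\\
B(s,\mu)&=O(\eps_1)&&\text{for null }\mu\text{ and }s\in[0,T]^2.
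\end{aligned}
\end{equation}

Now let $\mu$ be an axis label. The octahedron with vertices $\pm6Te_i$ contains $[-2T,2T]^3$. So \eqref{known} and Lemma \ref{convexity}(a) give $|G_\mu^\pm|\le C\Lambda T^2\le C\eps_1R/T$ on that cube. At the distant data points, \eqref{known} and the bound $\eta h_1(R)\le4\eps_1R/T$ give the following, for either superscript:
\begin{gather*}
G_{o_0}(\pm Re_1),\ G_{o_1}(\pm Re_2),\ G_{o_2}(\pm Re_2)\le C\eps_1R/T,\\
G_{o_0}(\pm Re_3)\le R+C\eps_1R/T.
\end{gather*}
We apply Lemma \ref{convexity}(b). It shows that $B(s,o_0)$ is independent of $s_1$, and that $B(s,o_1)$, $B(s,o_2)$ are independent of $s_2$, up to errors $O(\eps_1)$. It also shows that $|B(s,o_0)|\le1+C\eps_1$. Define
\[
u_0(k)=B((1,k),o_0),\qquad u_i(k)=B((k,1),o_i)/\omega(o_i)\quad(i=1,2).
\]
Then $|u_0|\le1+C\eps_1$, and at all integer points $s\in[1,T]^2$,
\begin{equation}\label{read}
U(s)=\bigl(B(s,o_i)/\omega(o_i)\bigr)_{i=0,1,2}+O(\eps_1).
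\end{equation}

So far we have used only convexity. Since $|F|_{m,Q}\le M$, \eqref{scale2} gives
\[
|\partial_Y^\gamma B|\le2M\sigma\rho^{m-1}/\lambda=2M\tau\qquad\text{for }|\gamma|=m-1.
\]
For small $\tau$, the function $B(s,\cdot)$ is therefore within $\eps_1$ of its Taylor polynomial of degree $m-2$ about $0$, at every label. Apply \eqref{relation} to this polynomial. Using \eqref{flat} and \eqref{read}, we find that $|\alpha_j\cdot U(s)-\beta_j|\le A\eps_1$ at the integer points of $I_j$, with $A$ depending only on $\Sigma$.

Finally, $u_0(1)=B((1,1),o_0)$ is an explicit combination of four values of $F$. This proves (ii), and completes the proof of Theorem \ref{simulation} in case (A).

\section{$C^m$ Interpolation by Monotone Functions}

Let $m\ge4$ and $n=13$. Monotonicity alone propagates information only along coordinate directions. To reach the diagonal segments $I_j$, we force $F$ to be close to a cubic polynomial whose partial derivatives nearly vanish on prescribed subspaces.

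We use the coordinates $x=(x_1,x_2,x_3)=(s_1,s_2,t)$ and $V=(Y,Z,\zeta)\in\R^{10}$, where
\[
Y=(Y',Y'')\in\R^3\times\R,\qquad Z=(Z_0,Z_1,Z_2),\qquad\zeta\in\R^3.
\]
For a small parameter $\tau$, we set in this section
\[
\rho=\tau^2,\qquad\sigma=\rho^m,\qquad\lambda=\tau\sigma,\qquad\pi V=(\rho Y,\ \sigma Z,\ \rho\sigma\zeta).
\]
We first work with the points $(x,v)=(x,\pi V)\in\R^{13}$, and then shrink the picture into $Q$.

\subsection{Labels and Data}

A \emph{test} $(\alpha,\beta,I)$ is the demand that $\alpha\cdot U\ge\beta$ on a segment $I=\{(r,r+d):a\le r\le b\}$. We use the tests $(\pm\alpha_j,\pm\beta_j,I_j)$ and $(\pm(1,0,0),-1,I_0)$, where $I_0$ joins $(1,1)$ to $(T,T)$. Together they express the links and the bound $|u_0|\le1$. The \emph{label} of a test is $\mu=(\alpha,d)\in\R^4$. The labels are distinct and nonzero.

Let $\mathcal K$ be the set of all $(x,V)$ with $x\in[1,T]^2\times[0,1]$ and $|V|\le10(T+\max_j|\alpha_j|)$.

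For $\xi\in\R^k$, put $\mathcal C(\xi)=k\sum_i\xi_i^3+|\xi|^2\sum_i\xi_i$. Then
\[
\partial_i\mathcal C=3k\xi_i^2+|\xi|^2+2\xi_i\textstyle\sum_l\xi_l\ge\frac12|\xi|^2.
\]
Define
\[
q_1=Z_1^2+Z_2^2,\qquad q_2=Z_0^2,\qquad q_3=|Z-Y'|^2+(\zeta_1-\zeta_2-Y'')^2,
\]
and let $P$ be the cubic polynomial
\begin{align*}
P(x,V)={}&\Lambda_1\Bigl[\mathcal C(x+\zeta)+\sum_{i=1}^3x_iq_i(V)\Bigr]+2\eta\sum_{i=1}^3x_i\\
&+\eta'\mathcal C(x,V)+\Lambda_2\Bigl[\mathcal C(V)+\sum_{l=1}^{10}V_l\Bigr].
\end{align*}
The parameters are chosen in the order $\eta,\eta',\Lambda_1,\tau,\Lambda_2$. We take $\eta\le\eps_1/T$, and then $\eta'$ so small that $\eta'|\nabla\mathcal C(x,V)|\le\eta$ on $\mathcal K$. For $i=1,2,3$, it follows that
\begin{gather}
\partial_{x_i}P\ge2\eta+\tfrac12\Lambda_1\bigl(|x+\zeta|^2+q_i\bigr)\quad\text{everywhere};\label{lower}\\
\partial_{x_i}P\le3\eta\quad\text{at the points of }\mathcal K\text{ where }\zeta=-x\text{ and }q_i=0.\label{upper}
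\end{gather}
Let $P_0(x,v)=\lambda P(x,\pi^{-1}v)$. We define preliminary data $(E_0,f_0)$ at three kinds of points.
\begin{itemize}
\item For each test $(\alpha,\beta,I)$ with label $\mu$, take the points $(s,t,\pi(\mu,0,0))$ with $s$ an endpoint of $I$ and $t\in\{0,1\}$. There $f_0=P_0-\lambda\beta t$.
\item Take the points $(s,t,0)$ with $s$ an endpoint of $I_0$ and $t\in\{0,1\}$. There $f_0=P_0+\lambda t$.
\item Take the grid $\{1,\dots,m\}^{13}$. There $f_0=P_0$.
\end{itemize}
For small $\tau$, these points lie in $Q_0=[-T-m,T+m]^{13}$. As a last parameter, choose $R\ge T+m$ larger than the absolute values of all the coefficients of $P_0$. Define
\[
E=R^{-1}E_0,\qquad f=R^{-m}f_0(R\,\cdot),\qquad\delta=R^{-m}\lambda\eps_1.
\]
These data are computable in polynomial time and satisfy (iii).

\subsection{From a Solution to an Interpolant}

Let $U$ come from a solution of $\Sigma$. Note that $|U|\le2$. Fix a smooth nondecreasing function $\kappa$ that equals $0$ on $(-\infty,0]$ and $1$ on $[\frac14,\infty)$. For a test with label $\mu$, set
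\[
\Gamma_\mu(x)=-\beta\psi(t)+(|\beta|+2|\alpha|)\bigl[(2+\psi(t))\kappa(s_1-b)-(2-\psi(t))\kappa(a-s_1)\bigr].
\]
This function is nondecreasing in $s_1$ and independent of $s_2$. It equals $-\beta t$ on $I\times[0,1]$. Moreover,
\begin{equation}\label{test}
\partial_t\Gamma_\mu(x)+\psi'(t)\,\alpha\cdot U(s_1,s_1+d)\ge0\quad\text{for all }x.
\end{equation}
For $s_1\in[a-\frac14,b+\frac14]$, this follows from \eqref{ext1} and \eqref{ext2}. For other $s_1$, one of the two factors $\kappa$ equals $1$.

Take smooth bumps $0\le\chi_\mu\le1$ on $\R^4$ with $\chi_\mu(\mu)=1$. We choose the supports to be disjoint balls that miss $0$, and so small that
\[
|Y'\cdot U(s_1,s_1+Y'')-\alpha\cdot U(s_1,s_1+d)|\le\eta\quad\text{on the support of }\chi_\mu.
\]
By \eqref{ext1}, the bumps can have moderate $C^m$ norms. Put
\[
\Gamma(x,Y)=\sum_\mu\chi_\mu(Y)\Gamma_\mu(x)+\Bigl(1-\sum_\mu\chi_\mu(Y)\Bigr)(1+|Y|^2)\psi(t).
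\]
From \eqref{test} and the inequality $1+|Y|^2\ge|Y'\cdot U(s)|$, we get
\begin{equation}\label{time}
\partial_t\Gamma(x,Y)+\psi'(t)\,Y'\cdot U(s)\ge-\eta-A|s_2-s_1-Y''|\quad\text{for all }x,Y.
\end{equation}
Let $0\le\Theta\le1$ be a smooth cutoff on $\R^{10}$, equal to $1$ on $[-\frac12,\frac12]^{10}$ and supported in $(-1,1)^{10}$. Define
\[
\Phi(x,V)=\Theta(\pi V)\bigl[\Gamma(x,Y)+\psi(t)\,Z\cdot U(s)\bigr].
\]

We claim that $\Phi+P$ is monotone on $\R^{13}$. Since $u_0$ enters $U$ only through $s_2$, and $u_1,u_2$ only through $s_1$, we have $\partial_{x_i}\Phi\ge-Cq_i^{1/2}$ for $i=1,2$. By \eqref{time},
\[
\partial_{x_3}\Phi\ge-\eta-A\bigl(|Z-Y'|+|s_2-s_1-Y''|\bigr)\ge-\eta-A\bigl(|x+\zeta|^2+q_3\bigr)^{1/2}.
\]
So \eqref{lower} gives $\partial_{x_i}(\Phi+P)\ge0$ for $i=1,2,3$, provided $\Lambda_1\ge A/\eta$. This bound is independent of $\tau$. For the other variables,
\[
\partial_{V_l}P\ge-C\Lambda_1|x||V|+\tfrac12\eta'|x|^2+\Lambda_2\bigl(1+\tfrac12|V|^2\bigr).
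\]
Once $\tau$ is fixed, $|\partial_{V_l}\Phi|\le A$ everywhere. A large $\Lambda_2$ therefore makes $\partial_{V_l}(\Phi+P)\ge0$. This proves the claim.

Let $G(x,v)=\lambda\Phi(x,\pi^{-1}v)$. For small $\tau$,
\[
\|G\|_{C^m(\R^{13})}\le A\bigl(\lambda\rho^{-m}+\lambda\sigma^{-1}\bigr)=2A\tau\le1.
\]
The function $F_0=G+P_0$ is monotone and equals $f_0$ on $E_0$. Hence $F_1=R^{-m}F_0(R\,\cdot)$ is monotone and equals $f$ on $E$. Because $P_0$ is cubic and $m\ge4$, the coefficients of $R^{-m}P_0(R\,\cdot)$ are at most $1$ in absolute value. Thus $\|F_1\|_{C^m([-2,2]^{13})}\le C$.

Finally, we compose $F_1$ with $\psi$ in each variable. The result is monotone on $\R^{13}$, has norm at most $C$, and agrees with $F_1$ on $Q$. This proves (i).

\subsection{From a Fit to an Approximate Solution}

Let $F$ be any $(M,\delta)$-fit. On $Q_0$, put $\widetilde G=R^mF(\cdot/R)-P_0$. Since $m\ge4$, we have $|\widetilde G|_{m,Q_0}\le M$. Also, $|\widetilde G|\le1$ on the grid $\{1,\dots,m\}^{13}$, and a polynomial of degree less than $m$ is determined by its values on that grid. By Taylor's theorem, the derivatives of $\widetilde G$ of order at most $3$ are bounded on $Q_0$ by a moderate number that depends only on $M$ and $T$.

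Let $\widetilde\Phi(x,V)=\lambda^{-1}\widetilde G(x,\pi V)$, and let $e^0,e^1,e^2$ be the coordinate vectors in $Z$. Define
\[
\widetilde\Gamma(x,Y)=\widetilde\Phi(x,Y,0,0),\qquad B_i(x)=\widetilde\Phi(x,0,e^i,0)-\widetilde\Phi(x,0,0,0),
\]
and $B=(B_0,B_1,B_2)$. We expand $\nabla_x\widetilde G$ in the variable $v$. Writing $z=\sigma Z$, we find on $\mathcal K$ that $\nabla_x(\widetilde\Phi-\widetilde\Gamma)$ differs from $\lambda^{-1}\sigma(Z\cdot\nabla_z)\nabla_x\widetilde G(x,0)$ by at most $A\lambda^{-1}(\rho\sigma+\sigma^2)\le A\tau$. This applies in particular at $V=(0,e^i,0)$. Hence, for small $\tau$,
\[
\bigl|\nabla_x\bigl(\widetilde\Phi-\widetilde\Gamma-Z\cdot B\bigr)\bigr|\le\eta\quad\text{on }\mathcal K.
\]
Since $F$ is monotone, $\partial_{x_i}\widetilde\Phi\ge-\partial_{x_i}P$. Evaluating at $\zeta=-x$ and using \eqref{upper}, we conclude that
\begin{equation}\label{key}
\partial_{x_i}\bigl[\widetilde\Gamma(x,Y)+Z\cdot B(x)\bigr]\ge-4\eta
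\end{equation}
whenever $(x,Y,Z,-x)\in\mathcal K$ and $q_i(Y,Z,-x)=0$. We use \eqref{key} three times, recalling that $\eta T\le\eps_1$.

First take $Z=0$ and $i=1,2$. Then $\widetilde\Gamma$ is nondecreasing in $s$, up to an error $O(\eps_1)$. For $t\in\{0,1\}$, the data at the endpoints of $I_0$ and of $I$ give
\begin{equation}\label{mflat}
\begin{aligned}
\widetilde\Gamma(s,t,0)&=t+O(\eps_1)&&\text{for }s\in[1,T]^2,\\
\widetilde\Gamma(s,t,\mu)&=-\beta t+O(\eps_1)&&\text{for }s\in I,
\end{aligned}
\end{equation}
where $(\alpha,\beta,I)$ is any test and $\mu$ is its label.

Next take $Y=0$, with $Z=\pm e^0$ and $i=1$, or with $Z=\pm e^1,\pm e^2$ and $i=2$. Let $t\in\{0,1\}$. By \eqref{mflat}, $B_0(s,t)$ is independent of $s_1$, and $B_1(s,t)$, $B_2(s,t)$ are independent of $s_2$, up to errors $O(\eps_1)$.

Last, take $Y=\mu$, $Z=\alpha$, $i=3$ and $s\in I$. Then $q_3=(s_2-s_1-d)^2=0$. Integrating \eqref{key} over $0\le t\le1$ and using \eqref{mflat}, we get
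\[
\alpha\cdot\bigl[B(s,1)-B(s,0)\bigr]\ge\beta-C\eps_1\quad\text{for }s\in I.
\]

Therefore the functions
\[
u_0(k)=B_0(1,k,1)-B_0(1,k,0),\qquad u_i(k)=B_i(k,1,1)-B_i(k,1,0)\quad(i=1,2)
\]
pass every test at the integer points, up to an error $A\eps_1$ with $A$ depending only on $\Sigma$. The number $u_0(1)$ is an explicit affine function of four values of $F$. This proves (ii), and completes the proof of Theorem \ref{simulation}.

\section{Computational Consequences}\label{consequences}

\begin{proof}[Proof of Theorem \ref{evaluation}]
Apply Lemma \ref{hard}, then Lemma \ref{links}, and then Theorem \ref{simulation} with accuracy $\eps/A$. The data are good by (i). By (ii), every fit $F$ yields an $\eps$-solution of the shift system with $u(1)=\mathcal O(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal L\in\EXP$. Add the condition $u(1)\ge0$ to the system of Lemma \ref{hard}. The new system has a solution if $w\in\mathcal L$, and has no $\eps$-solution otherwise. Lemma \ref{links} and Theorem \ref{simulation} now reduce $\mathcal L$ to the gap problem in polynomial time, for any fixed $M$. Since $N\le CJ$ does not depend on $M$, we may also take $M=C^\#2^N$.

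By the time hierarchy theorem, some $\mathcal L\in\EXP$ cannot be decided in time $O(4^{|w|})$. Our reduction for this language produces inputs of length at most $|w|^k$ for a fixed $k$ and all long $w$. The stated lower bound follows with $c=1/k$.

It remains to solve the gap problem in exponential time. We may assume $\delta\le1$. Let $\delta'=\delta/C$ for a large $C$, and suppose that the data are good, with interpolant $F$. Mollify $F$ at scale $\delta'$, and add $\delta'|x|^2$ in case (A), or $2\delta'\sum x_i$ in case (B). The resulting function has $C^m(Q)$ norm at most $C$ and $C^{m+1}(Q)$ norm at most $C/\delta$. Its Bernstein polynomial $P$ of degree $D$ in each variable approximates it in $C^m(Q)$ to within $C\delta^{-1}D^{-1/2}$. For $D=\lceil C\delta^{-4}\rceil$, we therefore have $|P-f|\le\delta$ on $E$, and
\[
|\partial^\gamma P(x)|\le C_1\ \ (|\gamma|\le m),\qquad
\partial_\xi^2P(x)\ge\delta'\ \text{ in (A)},\qquad\partial_iP(x)\ge\delta'\ \text{ in (B)},
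\]
for all $x\in Q$, all $\xi\in\partial Q$ and all $i$. Here $C_1$ depends only on $m$ and $n$.

Now impose these inequalities on an unknown polynomial of degree at most $D$ in each variable, but only for $x$ and $\xi$ in a grid of mesh about $\delta'/(CD^2)$. Together with the conditions on $E$, this is a linear program of size polynomial in $L$ and $1/\delta$. It is feasible when the data are good. Conversely, by Markov's inequality, any feasible $P$ has $\|P\|_{C^m(Q)}\le2C_1$ and has the required shape on $Q$. It is thus an $(M,\delta)$-fit if $C^\#\ge2C_1$. Linear programs can be solved in polynomial time \cite{GLS}, so the gap problem can be solved in time polynomial in $L$ and $1/\delta$. This is at most exponential in $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
For integers $T\ge3$ and $1\le p\le T$, consider the shift system
\[
u(1)=1,\qquad u(k+1)=-u(k)\quad(1\le k<T),\qquad u(p)\ge1.
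\]
It has a solution when $p$ is odd, and has no $\frac1{2T}$-solution when $p$ is even. Lemma \ref{links} converts it to a link system with a fixed number of links, of which a fixed number are single points. The integer $p$ enters only through some of the $d_j$, and these are affine in $p$.

By Theorem \ref{simulation}, there is an $N=N(m,n)$ with the following property. For every $T$ and $M$, there is a polynomial curve $\gamma:\R\to\R^{N(n+1)}$ of degree at most $3$ such that, for $p\in\{1,\dots,T\}$, the data $\gamma(p)$ are good when $p$ is odd and have no $(M,0)$-fit when $p$ is even.

Suppose that $S$ contains all good data and that all data in $S$ have an $(M,0)$-fit. Then $\gamma^{-1}(S)$ has at least $T/2$ connected components. However, the preimages of $S$ under all curves of degree at most $3$ form a definable family. Their numbers of components are therefore bounded \cite[Chapter 3]{vdD}. This is a contradiction for large $T$.

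For the last assertion, consider the set of inputs on which an algorithm of the stated kind returns a number below a given threshold. This set is definable in the real exponential field, which is o-minimal by Wilkie's theorem \cite{Wi}.
\end{proof}

\begin{remark}
For convex functions with $m=2$, the gap problem can be solved in polynomial time. By \cite{THG,ALM}, numbers $f_x$ and vectors $g_x$ $(x\in E)$ are the values and gradients of a convex function on $\R^n$ with $K$-Lipschitz gradient if and only if
\[
f_x-f_y-g_y\cdot(x-y)\ge\frac1{2K}|g_x-g_y|^2\qquad(x,y\in E).
\]
Take a large constant $K=K(n)$, assume $\delta\le1$, and add the conditions $|f_x-f(x)|\le\delta/2$ and $|g_x|\le K$. This defines a bounded convex set. If it is nonempty, mollification gives a $(K,\delta)$-fit. If the data are good, with interpolant $F$, then the jets of $F+\delta'|x|^2$, where $\delta'=\delta/4n$, satisfy the displayed inequalities with slack at least $\delta'|x-y|^2/2$. So the set contains a ball of radius $1/A$. The ellipsoid method \cite{GLS} distinguishes this case from the empty one in polynomial time.
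\end{remark}

\end{document}
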